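\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\newword}[1]{\textbf{#1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\diam}{diam}
\newcommand{\restate}[2]{\medskip\noindent\textbf{Theorem~\ref{#1}.} \textit{#2}\medskip}

\title{Quasisymmetric Classification of Finitely Ramified Julia Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the finitely ramified Julia sets of subhyperbolic rational maps up to quasisymmetry. This class includes the Julia sets of all postcritically finite polynomials. We prove that a homeomorphism between two such Julia sets is a uniform limit of quasisymmetries if and only if it is ``balanced'', which is a condition on H\"older exponents along finitely many grand orbits. For unicritical polynomials the condition is automatic, so topology determines the quasisymmetry class. In general it is not, and we find infinitely many hyperbolic polynomials whose Julia sets are connected, homeomorphic, and pairwise quasisymmetrically inequivalent. The proof uses Rabin's theorem on tree automata to replace an arbitrary balanced homeomorphism by one with bounded geometry.
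\end{abstract}

\maketitle

\section{Introduction}

A homeomorphism $h$ between metric spaces is a \newword{quasisymmetry} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that $d(x,y)\le t\,d(x,z)$ implies $d(hx,hy)\le \eta(t)\,d(hx,hz)$. Since Tukia and V\"ais\"al\"a introduced this notion~\cite{TV}, a central problem has been to decide when two homeomorphic spaces are quasisymmetrically equivalent. Ha\"issinsky and Luo recently solved this problem for limit sets of geometrically finite Kleinian groups~\cite{HL}, confirming the Kleinian case of a conjecture of Luo, Mj, and Mukherjee~\cite{LMM}. In particular, two homeomorphic convex cocompact limit sets that contain no Sierpi\'nski carpet are always equivalent.

Ha\"issinsky and Pilgrim raised the same problem for hyperbolic Julia sets, and used conformal dimension to distinguish certain carpets and Cantor sets of circles~\cite{HP}. Postcritically finite carpet Julia sets are now known to be rigid~\cite{BLM}. Neither method applies to connected Julia sets of hyperbolic polynomials, which have conformal dimension one and often have many quasisymmetries~\cite{LM,BF}.

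These Julia sets are finitely ramified, and in that setting the published results concern particular topological types, such as the basilica~\cite{LMM}, uniformly branching trees~\cite{BM}, and topologically rigid fractals~\cite{BF}. The theory of undistorted metrics developed by Belk and Forrest~\cite{BF} produces a quasisymmetry once the cells of two spaces have been paired off. However, a homeomorphism between unrelated Julia sets need not pair off their cells in any useful way.

In this paper we solve the problem for all finitely ramified subhyperbolic Julia sets. There is just one obstruction. At certain preperiodic points, some branches of the Julia set are ``rigid'', in the sense that a homeomorphism has no choice about its H\"older exponent along them. A homeomorphism is \newword{balanced} if the rigid branches at each point all receive the same exponent (see Definition~\ref{def:balanced}).

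\begin{theorem}\label{thm:Julia}
Let $f$ and $g$ be subhyperbolic rational maps whose Julia sets are connected and have finite invariant branch cuts, for example any two postcritically finite polynomials. Then a homeomorphism $J_f\to J_g$ is a uniform limit of quasisymmetries if and only if it is balanced. In particular, $J_f$ and $J_g$ are quasisymmetrically equivalent if and only if there is a balanced homeomorphism between them.
\end{theorem}

The maps need not have the same degree, and the homeomorphism need not respect the dynamics. For quadratic polynomials the obstruction disappears.

\newcommand{\textUni}{Let $f$ and $g$ be postcritically finite unicritical polynomials. Then every homeomorphism $J_f\to J_g$ is a uniform limit of quasisymmetries.}
\begin{theorem}\label{thm:Uni}\textUni
\end{theorem}

In higher degrees the obstruction does occur, so the direct analog of the theorem of Ha\"issinsky and Luo fails even for hyperbolic polynomials.

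\newcommand{\textEx}{There are infinitely many hyperbolic polynomials whose Julia sets are connected, pairwise homeomorphic, and pairwise quasisymmetrically inequivalent.}
\begin{theorem}\label{thm:Ex}\textEx
\end{theorem}

Section~\ref{subsec:outline} gives the definitions and the general form of the classification. Section~\ref{subsec:apps} explains how it applies to Julia sets, and Section~\ref{subsec:questions} lists some problems that we leave open.

\subsection{Outline of the theory}\label{subsec:outline}

\subsubsection*{Fractals of finite type}
Let $X$ be a compact, connected, locally connected metrizable space with more than one point. A \newword{region} is a nonempty connected open set with finite boundary. The \newword{branches} at a point $x$ are the ends of $X\setminus\{x\}$. When there are finitely many, they correspond to the components of $N\setminus\{x\}$ for any small connected open neighborhood $N$ of~$x$. A point with at least two branches is a \newword{local cut point}.

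\begin{definition}
Let $\emptyset=V_0\subseteq V_1\subseteq\cdots$ be finite subsets of $X$. Their points are \newword{vertices}, and the components of $X\setminus V_n$ are \newword{$\boldsymbol n$-cells}. We call $X$ a \newword{fractal of finite type} if the following hold.
\begin{enumerate}
\item The largest diameter of an $n$-cell tends to $0$.
\item Each vertex is a local cut point with finitely many branches.
\item The cells are divided into finitely many types, and for any cells $E,E'$ of the same type there is a \newword{canonical homeomorphism} $(\ol E,E)\to(\ol{E'},E')$. These maps are closed under composition, and they carry the children of $E$ canonically to the children of~$E'$.
\end{enumerate}
\end{definition}

Our cells are open, and their closures form a finitely ramified cell structure in the sense of~\cite{BF}. By \cite[Lemma~2.2]{BF}, a metric is \newword{undistorted} for such a structure if and only if the closed cells satisfy the following, with uniform constants.
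\begin{enumerate}
\item[(U1)] Intersecting cells of the same level have comparable diameters.
\item[(U2)] The diameter of a cell is comparable to that of its parent.
\item[(U3)] For some $k$, descending $k$ levels at least halves the diameter.
\item[(U4)] If two cells of the same level are disjoint but have intersecting parents, then their distance is at least a constant times their diameters.
\end{enumerate}
Any two undistorted metrics for the same structure are quasisymmetrically equivalent \cite[Theorem~9(1)]{BF}.

In a fractal of finite type there is a $k$ such that each $n$-cell contains two disjoint closed $(n+k)$-cells, and no closed $(n+k)$-cell contains two points of~$V_n$. Hence \cite[Theorem~11 and Remark~2.8]{BF} give an undistorted metric for which $n$-cells have diameter comparable to $\alpha^{-n}$, for some $\alpha>1$. We fix one and call it the \newword{standard metric}.

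\subsubsection*{Balanced homeomorphisms}
Let $\beta$ be a branch at $x$. A \newword{tail} of $\beta$ is a region $U$ with $\{x\}\subsetneq\partial U$ that contains $\beta$ and no other branch at~$x$. An \newword{approach arc} is an arc from $\partial U\setminus\{x\}$ to $x$ whose interior lies in~$U$. If $h$ carries $\beta$ to a branch at $x'$, its \newword{exponent} along $\beta$ is the limit
\[
\lim_{y\to x,\ y\in U}\frac{\log d(h(y),x')}{\log d(y,x)}
\]
for the standard metrics, when it exists. A \newword{partial homeomorphism} is a homeomorphism between open subsets of fractals of finite type.

\begin{definition}\label{def:balanced}
Every partial homeomorphism is $0$-balanced. Suppose that $k$-balanced maps have been defined.
\begin{enumerate}
\item Two branches are \newword{$\boldsymbol k$-equivalent} if some $k$-balanced homeomorphism of tails carries one to the other.
\item A branch $\beta$ at $x$ with tail $U$ is \newword{$\boldsymbol k$-flexible} if there are points $w_j\to x$ in $U$, with branches $\beta_j$ that are $k$-equivalent to $\beta$, such that every approach arc passes through $w_j$ and arrives there through~$\beta_j$. Otherwise $\beta$ is \newword{$\boldsymbol k$-rigid}.
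\item A $k$-balanced map is \newword{$\boldsymbol{(k+1)}$-balanced} if, at each local cut point of its domain, it has the same exponent along all $k$-rigid branches.
\end{enumerate}
A map is \newword{balanced} if it is $k$-balanced for all $k$, and a branch is \newword{rigid} if it is $k$-rigid for some~$k$.
\end{definition}

For example, a branch of the basilica that runs along a Fatou boundary circle is flexible. A branch that runs through a discrete sequence of touching circles is rigid. The recursion allows for a branch that is topologically flexible, but whose copies of itself are told apart by the exponents at nearby points.

Proposition~\ref{prop:exponents} shows that the exponents in (3) exist and depend only on the branch and its image. It also shows that the recursion stabilizes, and that only finitely many points are involved up to canonical homeomorphisms. So a homeomorphism is balanced precisely when it preserves a labelling of pairs of branches by a finite set.

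\newcommand{\textMain}{Let $X$ and $Y$ be fractals of finite type with undistorted metrics. A homeomorphism $X\to Y$ is a uniform limit of quasisymmetries if and only if it is balanced.}
\begin{theorem}\label{thm:Main}\textMain
\end{theorem}

\subsubsection*{The method}
We describe $Y$ by finitely many cutting rules, and use the given homeomorphism to transfer the cuts to~$X$. The result may be arbitrarily distorted. However, for well-chosen rules only a bounded amount of information crosses the boundary of each cell of~$X$. A finite tree automaton can then check that the rules are obeyed, and Rabin's theorem gives a self-similar way of obeying them. Finally we adjust the exponents along the flexible branches.

Several ingredients have precedents. Our exponents are analogous to the stretch factors of Cashen and Martin for groups with two-ended splittings~\cite{CM}, which are also combined with an iterated refinement. The cutting rules are modelled on the description of regular words by powers and shuffles~\cite{Hei,BE}. Coding one decomposition inside another with bounded overlap is an idea from the logic of graphs~\cite{Cou,BP}, and Bartholdi has used monadic logic on postcritically finite self-similar graphs~\cite{Bar}.

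\subsection{Applications to Julia sets}\label{subsec:apps}

A rational map is \newword{subhyperbolic} if every critical orbit is finite or converges to an attracting cycle. Following~\cite{BF}, a \newword{finite invariant branch cut} is a finite set $S\subset J_f$ with $f(S)\subseteq S$ such that $f$ is injective on each component of $J_f\setminus f^{-1}(S)$.

In Section~\ref{sec:Julia} we check that the Julia sets of Theorem~\ref{thm:Julia} have finite type and that the spherical metric on them is undistorted. Equality of exponents can also be tested in the spherical metric, so the notion of a balanced map does not depend on~$S$.

Theorem~\ref{thm:Uni} implies that the quasisymmetry group of a postcritically finite quadratic Julia set is dense in its homeomorphism group. Connected hyperbolic Julia sets are quasisymmetrically equivalent to postcritically finite ones~\cite{McM}, so the theorem also covers every hyperbolic parameter in the Mandelbrot set. Duchesne and Tarocchi have recently classified these Julia sets up to homeomorphism~\cite{DT}, and their classification is therefore also the quasisymmetric one. For instance, all real primitive centers of period greater than one have Julia sets quasisymmetrically equivalent to the airplane.

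\subsection{Open questions}\label{subsec:questions}

We treat Julia sets as abstract metric spaces, and we do not claim that our quasisymmetries extend to the sphere.

\begin{question}
Suppose that Definition~\ref{def:balanced} is restricted to maps that respect the planar embeddings. Does it then characterize quasiconformal equivalence of finitely ramified Julia sets?
\end{question}

\begin{question}
Does Theorem~\ref{thm:Julia} extend to maps with parabolic cycles, or to Julia sets that are only countably ramified?
\end{question}

\numberwithin{theorem}{section}

\section{Rigid branches}

In this section we prove the basic properties of balanced maps, including the ``only if'' half of Theorem~\ref{thm:Main}. Until Section~\ref{sec:Julia}, all spaces have finite type and carry their standard metrics.

\subsection{Preliminaries}\label{subsec:prelim}

A family of sets is \newword{null} if for each $\epsilon>0$ only finitely many members have diameter greater than~$\epsilon$. A connected set that misses $V_n$ lies in an $n$-cell. Hence a family of connected sets is null whenever each vertex lies in only finitely many members.

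The number of branches at a point is uniformly bounded. For vertices this follows from finite type, and any other point has at most as many branches as a small cell around it has boundary points. Regions and their closures are arcwise connected.

By \cite[Lemma~2.1]{BF} we have $d(x,y)\asymp\alpha^{-n}$, where $n$ is the last level at which $x$ and $y$ lie in intersecting closed cells. This has three consequences.
\begin{itemize}
\item Any two points are joined by an arc of diameter comparable to their distance.
\item A canonical map from an $m$-cell to an $n$-cell multiplies distances by $\alpha^{m-n}$, up to a uniformly bounded factor.
\item The number of points of $V_{n+t}$ in a set of diameter $\lesssim\alpha^{-n}$ is bounded in terms of~$t$.
\end{itemize}

For a region $F$, let $\Sigma(F)$ be the set of points of $F$ that separate two points of $\partial F$ in~$\ol F$. This set is closed in~$F$ and consists of local cut points. Conversely, a local cut point lies in $\Sigma(F)$ for every small region $F$ containing it. A \newword{segment} is a region $I$ with exactly two boundary points. Every arc in $\ol I$ between them passes through $\Sigma(I)$ in the same order.

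The \newword{carrier} of a set with more than one point is the deepest cell containing it. Two sets have the same \newword{shape} if a canonical map between their carriers takes one to the other. A closed set $K$ is \newword{regular} if the pairs $(E,K\cap\ol E)$ fall into finitely many classes under canonical maps.

A condition is \newword{definable} if it can be written in monadic second-order logic on the tree of cells, with regular parameters. This includes every statement obtained by quantifying over points, cells, and open or closed sets. Appendix~\ref{app} gives the details, and derives the following lemma from Rabin's theorem.

\begin{lemma}\label{lem:Rabin}\leavevmode
\begin{enumerate}
\item If a definable condition on finitely many closed sets, or sets of cells, has a solution, then it has a regular solution. A closed set is definable if and only if it is regular.
\item Given finitely many definable relations between a cell $E$ and closed subsets of $\ol E$, the cells fall into finitely many definable classes such that canonical maps within a class preserve these relations.
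\item A definable family of nondegenerate connected open or closed sets has finitely many shapes, provided that each vertex lies in only finitely many members.
\end{enumerate}
\end{lemma}

\subsection{Exponents}

\begin{proposition}\label{prop:exponents}
The following hold for every $k\ge0$.
\begin{enumerate}
\item The $k$-balanced maps form a pseudogroup containing the canonical maps and the quasisymmetries. A partial homeomorphism that is $k$-balanced away from a point $w$, and acts on the branches at $w$ as some $k$-balanced map defined near $w$ does, is $k$-balanced.
\item Every local cut point of $X$ with a $k$-rigid branch is regular. Up to canonical maps of open cells, these points belong to a finite list that does not depend on~$k$.
\item Let $\beta$ and $\beta'$ be $k$-rigid branches at regular points. All $k$-balanced homeomorphisms of tails carrying $\beta$ to $\beta'$ have the same exponent, which is positive and finite.
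\end{enumerate}
\end{proposition}

We use induction on $k$. Part (1) is trivial for $k=0$, and for $k+1$ it follows from the proposition for~$k$. Indeed, $k$-balanced maps preserve $k$-rigidity, exponents multiply under composition, and canonical maps have exponent~$1$. A quasisymmetry cannot have two different exponents at $x$, since every tail contains points at each small distance from~$x$. So it suffices to deduce (2) and (3) from~(1).

\begin{proof}[Proof of part (2)]
The claim is clear for vertices, so let $\beta$ be a $k$-rigid branch at a local cut point $x$ that is not a vertex. Choose a region $N\ni x$ such that the components of $N\setminus\{x\}$ are tails. Let $U$ be the one containing $\beta$, and let $U^*$ be another. For each small cell $E\ni x$, put $A=\partial E\cap U$ and choose $b\in\partial E\cap U^*$.

Let $\Omega$ be the set of $w\in E$ that have a branch, $k$-equivalent to $\beta$, through which every arc in $\ol E$ from $A$ to $b$ arrives at~$w$. These arcs order $\Omega$ linearly, and $x\in\Omega$. If $w\in\Omega$ precedes $x$, then every approach arc of $U$ arrives at $w$ through the same branch. Since $\beta$ is $k$-rigid, $x$ must be the first point of $\Omega$ once $E$ is small.

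There are finitely many triples $(E,A,b)$ up to canonical maps. So two of the cells $E\supset E'$ around $x$, a bounded number of levels apart, have canonically equivalent triples. The canonical map $E\to E'$ preserves first points, so $x$ is its fixed point. There are finitely many such fixed points up to canonical maps, and each is definable.
\end{proof}

\begin{proof}[Proof of part (3)]
Let $\beta$ be a branch at the regular point $x$. Among the cells containing $\beta$, two are related by a canonical map fixing~$x$. A power $\phi$ of this map satisfies $\phi(\ol U)\subset U\cup\{x\}$ for some tail $U$ of~$\beta$.

A \newword{wall} is a continuum in $U$, possibly a point, that meets every approach arc. For example, any continuum in $U$ containing $\partial\phi(U)\setminus\{x\}$ is a wall. A point lies \newword{beyond} a wall $Z$ if it is in the component of $x$ in $(U\cup\{x\})\setminus Z$. We write $Z<Z'$ if $Z'$ lies beyond~$Z$. This is a partial order in which disjoint walls are comparable. Near $x$ these notions do not depend on the tail, so homeomorphisms of tails preserve them. We need two observations.

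\begin{enumerate}
\item[(a)] An increasing sequence of walls that is bounded above converges to a one-point wall $w$, and all approach arcs arrive at $w$ through the same branch. This holds because the walls form a null family, and they meet each approach arc in order.
\item[(b)] After replacing $\phi$ by a power, there are walls $Z_n=\phi^n(Z_0)$ with $Z_0<Z_1<\cdots$, and an integer $c$, such that fewer than $c$ disjoint walls can meet any one~$Z_n$. If there are one-point walls near $x$, take $Z_0$ to be one. Otherwise take any wall $Z_0$ near~$x$. By compactness and rescaling, every wall meeting $Z_n$ then has diameter $\gtrsim\diam Z_n$, and counting vertices gives the bound.
\end{enumerate}

\smallskip\noindent\textit{Claim. If $m$ is large and $m<n$, then no $k$-balanced map $\theta$ from $\beta$ to itself, which is defined and preserves walls from $Z_m$ onwards, satisfies $\theta(Z_m)>Z_{m+1}$ and $\theta(Z_n)<Z_n$.}
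\smallskip

Suppose that $\theta$ does, and put $\psi=\phi^{-1}\theta$. The walls $\psi^j(Z_m)$ increase and stay before~$Z_n$. By (a) they converge to a point $w_1$, and $\psi$ fixes $w_1$ and its arrival branch. Let $O$ be the component of $U\setminus\{w_1\}$ containing that branch. The other components lie beyond $Z_m$ and have boundary in $\{w_1,x\}$, so $\psi$ permutes them.

Define a homeomorphism $\chi\colon U\to\phi(U)$ to be $\phi$ on $O$ and $\theta$ on $U\setminus O$. It acts on the branches at $w_1$ as $\theta$ does, so it is $k$-balanced by~(1). It agrees with $\phi$ except beyond $Z_m$, and $\chi(Z_n)<Z_n$.

Let $e\colon U\to U$ be the map that is the identity on $U\setminus\phi(U)$ and satisfies $e\phi=\chi e$. It is injective and locally of the form $\chi^j\phi^{-j}$, so it is a $k$-balanced open embedding. The walls $e(Z_j)=\chi^j(Z_0)$ increase and stay before $Z_n$, so they converge to a point~$w_2$.

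Choose a continuum $K\subset U$ containing $Z_0$ and $\phi(U)\setminus\phi^2(U)$. The sets $e(\phi^jK)$ form finitely many disjoint families, so they are null and also converge to~$w_2$. Hence $e$ maps $\phi(U)$ onto a tail of the arrival branch at~$w_2$. The points $\phi^j(w_2)$ now show that $\beta$ is $k$-flexible. This contradiction proves the claim.

\smallskip
Choose $\phi'$ and $Z_n'$ for $\beta'$ in the same way, and let $h_1,h_2$ be $k$-balanced maps from $\beta$ to~$\beta'$. By (b), for large $n$ there are integers $\tau_i(n)$ with
\[
Z'_{\tau_i(n)}<h_i(Z_n)<Z'_{\tau_i(n)+c}.
\]
For all large $m,n$ and all $L\ge1$ we have
\begin{equation}\label{eq:tau}
\tau_2(n+L)-\tau_2(n)\le\tau_1(m+L+1)-\tau_1(m)+2c.
\end{equation}
Otherwise, put $r=\tau_2(n)+c-\tau_1(m)$ and $\theta=\phi^{m+1-n}h_2^{-1}(\phi')^rh_1$. Then $\theta(Z_m)>Z_{m+1}$ and $\theta(Z_{m+L+1})<Z_{m+L+1}$, contrary to the claim.

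Fixing $m$ in \eqref{eq:tau} shows that $\tau_2(n)/n$ is bounded. Summing \eqref{eq:tau} over consecutive blocks gives
\[
L\limsup\frac{\tau_2(n)}n\le(L+1)\liminf\frac{\tau_1(n)}n+2c.
\]
Letting $L\to\infty$, we see that $\tau_i(n)/n$ has a limit that does not depend on the map. Points beyond $Z_n$ but not beyond $Z_{n+1}$ have distance $\asymp\alpha^{-pn}$ from $x$, where $\phi$ shifts levels by $p$, and likewise for~$\beta'$. So the exponent exists, is finite, and is independent of the map. It is positive because the same argument applies to the inverse.
\end{proof}

\subsection{Junctions}

The set of $k$-rigid branches at local cut points grows with $k$, and it stabilizes by Proposition~\ref{prop:exponents}(2). So for given $X$ and $Y$ and for large $k$, the $k$-balanced maps are exactly the balanced ones.

A \newword{pair} is an ordered pair of distinct branches at one point. Two pairs are \newword{equivalent} if a balanced map defined near that point carries one to the other. A \newword{junction} is a pair of rigid branches. There are finitely many junctions up to canonical maps.

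\begin{lemma}\label{lem:junction}
A homeomorphism $h\colon X\to Y$ is balanced in each of the following cases:
\begin{enumerate}
\item $h$ takes every junction to an equivalent pair.
\item $h$ is a uniform limit of balanced homeomorphisms, for example of quasisymmetries.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose inductively that $h$ is $k$-balanced, and let $\beta_1,\beta_2$ be distinct $k$-rigid branches at~$x$. By Proposition~\ref{prop:exponents}(3), it suffices to find a balanced map that acts on this pair as $h$ does. In case (1) this is the hypothesis.

In case (2), let $h_n\to h$ and put $g_n=h^{-1}h_n$. These maps are $k$-balanced and tend to the identity. Fix small tails $U_1,U_2$ of the two branches. Let $\gamma$ be an approach arc of $U_1$ followed by a reversed approach arc of~$U_2$. For large $n$, independent of $\gamma$, the arc $g_n^{-1}(\gamma)$ must arrive at $x$ through $\beta_1$ and leave through~$\beta_2$. So every such $\gamma$ arrives at $g_n(x)$ through $g_n(\beta_1)$ and leaves through $g_n(\beta_2)$.

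If $g_n(x)\in U_i$ for infinitely many $n$, then $\beta_i$ is $k$-flexible. Hence $g_n$ eventually fixes $x$ and both branches, and $h_n$ is the required map.
\end{proof}

\section{Dissections}

In this section we describe $Y$ by a finite system of rules. We then show that these rules can be followed in a self-similar way on any fractal that is the image of $Y$ under a balanced homeomorphism.

\subsection{Rules and matchings}

A \newword{dissection} of $X$ is a null family of regions called \newword{pieces}, arranged in a tree with root~$X$. Each piece $F$ has a nonempty relatively closed subset $C_F$, called its \newword{cut}, and its children are the components of $F\setminus C_F$. We require that either $C_F$ is finite or $F$ is a \newword{shuffle}. The latter means that $F$ is a segment, $C_F\subseteq\Sigma(F)$, and $C_F\cup\partial F$ has no isolated points.

The boundary of a child of a shuffle is either one point of $C_F$ or two consecutive points of~$C_F$. Let $p<q$ be consecutive points of $C_F$, or let $p=q$ be a point that belongs to no consecutive pair. If some child has boundary in $\{p,q\}$, then the union of $\{p,q\}$ with all such children is an \newword{item} with \newword{endpoints} $p$ and~$q$. The items are disjoint continua. An \newword{interval} is the segment between two items, where a boundary point of $F$ may stand in for an item. A shuffle with no items is an open arc.

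A \newword{system of rules} has a finite set of labels, with one rule for each label. In a dissection that \newword{follows} the rules, each piece has a label and a numbering of its boundary points, and the root has a prescribed label. There are two kinds of rule.
\begin{itemize}
\item The cut is a numbered finite set. The rule gives a numbered list of the children with their labels. It identifies each boundary point of each child with a cut point or a boundary point of the piece.
\item The piece is a shuffle whose items are colored by a given finite set, and \emph{the items of each color accumulate at every point of the cut}. For each color, the rule says whether there are one or two endpoints. It gives a numbered list of the children in the item with their labels, and identifies their boundary points with endpoints.
\end{itemize}
A \newword{matching} is a homeomorphism that carries pieces to pieces and preserves all labels, colors, and numberings.

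\begin{lemma}\label{lem:matching}
If $F$ and $F'$ are pieces with the same label, in dissections that follow the same rules, then there is a matching $\ol F\to\ol{F'}$. The same holds for intervals in shuffles with the same label.
\end{lemma}
\begin{proof}
Pair off the descendants from the top down. For finite cuts the rule dictates the pairing. For shuffles, a back-and-forth argument gives a bijection between the items that preserves order and color. In an open arc we use a countable dense set of points as the items.

Replace each shuffle cut by a succession of finite cuts, removing the endpoints of one item at a time. Nested intervals shrink to points because the items are dense, so we obtain two isomorphic dissections with finite cuts. At each depth, the closures of the pieces form finite covers with the same intersection pattern, and the mesh of these covers tends to~$0$. So the isomorphism induces a homeomorphism.
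\end{proof}

Let $\beta$ be a branch at a point $v\in C_F$ that lies in a child of~$F$. The descendants containing $\beta$ form a nested sequence. Either this sequence ends in a shuffle with boundary point $v$, or it is infinite and all of its members have finite cuts. In the second case we call $\beta$ a \newword{chain branch}.

The \newword{name} of $\beta$ consists of the label of $F$, the number of $v$ (or the color of its item and which endpoint it is), and the child numbers leading down to the first piece that contains $\beta$ and no other branch at~$v$. Matchings preserve names, so by Lemma~\ref{lem:matching} there are finitely many names.

\subsection{A normal form}

\begin{proposition}\label{prop:normal}
For every $\epsilon>0$, there is a dissection $\cD$ of $Y$ that follows a system of rules and has the following properties.
\begin{enumerate}
\item The root has a finite cut, and its children have diameter less than~$\epsilon$.
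\item Every local cut point lies in a cut.
\item Every chain branch is rigid.
\item Both branches of every junction have names, and pairs with the same names are equivalent.
\end{enumerate}
\end{proposition}

Let $\Lambda_n$ be the union of $V_n$ with the sets $\Sigma(E)$ for all $n$-cells~$E$. These closed sets increase with $n$, and their union is the set of local cut points. A \newword{block} is a component of some $Y\setminus\Lambda_n$. Blocks are definable. They have finitely many shapes, by Lemma~\ref{lem:Rabin}(3) applied to one cell of each type.

\begin{lemma}\label{lem:blocks}
Let $B$ be a region that is a component of $Y\setminus\Lambda_j$, and let $n>j$. There is a finite regular set $P$ with $B\cap V_n\subseteq P\subseteq B\cap\Lambda_n$ such that each component $I$ of $B\setminus P$ that meets $\Lambda_n$ is a segment with $\Sigma(I)=I\cap\Lambda_n$.
\end{lemma}
\begin{proof}
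For each $n$-cell $E$ with $\Sigma(E)\ne\emptyset$, choose a finite tree $T\subseteq\ol E$ that contains $\partial E$ and has its leaves in~$\partial E$. Then $\Sigma(E)\subseteq T$. Divide $T$ into open edges at its branch points and at~$\partial E$. Let $P'$ consist of $V_n\cup\partial B$, the branch points that lie in $\Sigma(E)$, and the extreme points of $\ol{e\cap\Sigma(E)}$ for each edge~$e$. This is a finite subset of~$\Lambda_n$.

Let $x\in\Sigma(E)\setminus P'$ lie on the edge $e$. Let $p$ and $q$ be the nearest points of $P'$ on either side, and let $I$ be the component of $x$ in $E\setminus P'$. Each point of $e\cap\Sigma(E)$ separates the two halves of $T$ in $\ol E$, and each of $p,q$ is such a point or a limit of such points. So every arc in $\ol E$ from $x$ to $P'$ passes through $p$ or $q$, and $\partial I=\{p,q\}$.

It follows that the points of $I\cap\Sigma(E)$ separate $p$ from~$q$. Conversely, an arc joining two points of $\partial E$ that are separated by $x$ must cross $I$, so it contains~$\Sigma(I)$. Thus $P=P'\cap B$ has the required property, and Lemma~\ref{lem:Rabin}(1) gives a regular set of the same size with this property.
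\end{proof}

For a segment $I$, let $\Gamma_I$ be the pseudogroup of balanced maps between open subsets of $I$ that preserve $\Sigma(I)$ and its order. By an \newword{invariant set} we mean a $\Gamma_I$-invariant subset of $\Sigma(I)$ that is closed in~$I$.

\begin{lemma}\label{lem:invariant}
A definable segment $I$ has finitely many invariant sets, and each is definable. If $C$ is a nonempty invariant set, then each component $I'$ of $I\setminus C$ that meets $\Sigma(I)$ is a definable segment with $\Sigma(I')=I'\cap\Sigma(I)$, and it has fewer invariant sets than~$I$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:Rabin}(2), the cells fall into finitely many classes whose canonical maps restrict to elements of~$\Gamma_I$. These maps preserve any invariant set $K$, so $\ol K$ is regular. Moreover, $K$ is determined by recording, for each class, whether its cells meet $K$ and which of their vertices of the next level lie in~$K$. So there are finitely many choices for~$K$.

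The component $I'$ lies between two consecutive points of $C\cup\partial I$, which gives the first assertion about it. If $K'$ is an invariant set for $I'$, then the closure $K$ of its $\Gamma_I$-saturation satisfies $K\cap I'=K'$. So the map $K'\mapsto K$ is injective, and $C$ is not in its image.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:normal}]
We first construct a dissection $\cD_0$ that has every required property except the density of each color, and then we recolor it.

\smallskip\noindent\textit{Step 1: The construction.}
Start with the block $Y$. Given a block $B$, let $n$ be the least integer for which $B$ meets $V_n$, except that for $B=Y$ we take $n$ large enough to ensure~(1). Cut $B$ at the set $P$ of Lemma~\ref{lem:blocks}. Each child is either a block or a segment $I$ for which the components of $I\setminus\Sigma(I)$ are blocks.

To cut such a segment, choose a minimal nonempty invariant set~$C$. Its set of limit points in $I$ is invariant, so $C$ is either discrete or has no isolated points.

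If $C$ is discrete, remove its points one at a time, starting with any one of them and working outwards.

If $C$ has no isolated points, define items as for a shuffle, ignoring the first and last points of $C$ if they exist. By Lemma~\ref{lem:Rabin}(2) and (3), the items fall into finitely many definable classes under maps in $\Gamma_I$ defined on their neighborhoods. The set of points of $I$ at which a given class accumulates is invariant, so it is either $C$ or empty. Call the class \newword{exceptional} in the second case.

Let $C'$ consist of the endpoints of the exceptional items and the first and last points of $C$, if any. This set is closed and discrete in $I$, and we remove it one point at a time as before. Each component $F$ of $I\setminus C'$ that meets $C$ becomes a shuffle with cut $C\cap F$. Any class of items that occurs in $F$ accumulates at every point of this cut.

In both cases we reach the components of $I\setminus C$. We repeat the process on those that meet $\Sigma(I)$, and by Lemma~\ref{lem:invariant} we arrive at blocks after boundedly many rounds.

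Make all choices once for each shape of block or segment, and transport them by canonical maps. By Lemma~\ref{lem:Rabin}(2) and (3), each round produces finitely many shapes of pieces, even when their intersections with $C$ and $C'$ are recorded. So the pieces form a null family, and they fall into finitely many classes under canonical maps that preserve all further cuts. Use these classes as labels. Color each item by its shape together with the order of its endpoints. This defines the rules and~$\cD_0$.

\smallskip\noindent\textit{Step 2: Properties of $\cD_0$.}
Every point of every $\Lambda_n$ is eventually cut, which gives~(2).

For (3), suppose that a chain branch $\beta$ at $v$ is not rigid. Then it has one-point walls converging to~$v$. Those near $v$ separate boundary points of a fixed small cell, so they lie in a fixed~$\Lambda_n$. Hence only finitely many blocks contain~$\beta$. So $v$ is a boundary point of one of our segments $I$, and it is the limit of the discrete set $C$ or of exceptional items.

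Since $\beta$ is not rigid, a balanced map carries it to the arrival branch at some $w\in\Sigma(I)$. Near $v$ and $w$, the points of $\Sigma(I)$ in these two branches are exactly their one-point walls. So on a small tail this map belongs to~$\Gamma_I$. But then the discrete set $C$, or an exceptional class, accumulates at $w\in I$, which is a contradiction.

For (4), pairs with the same names are related by canonical maps. A branch $\beta$ with no name lies at a point $x$ of a shuffle cut, and the cut accumulates at $x$ within~$\beta$. By minimality, the $\Gamma_I$-orbit of $x$ accumulates at $x$ from the same side. Since $\Gamma_I$ preserves order, the corresponding images of $\beta$ show that $\beta$ is not rigid.

\smallskip\noindent\textit{Step 3: Recoloring.}
A \newword{task} consists of a shuffle, one of its colors, and a basic open set meeting its cut. By Step~1, this open set contains arbitrarily small items $u$ that are images of an item $u_0$ of $\cD_0$ of that color, under balanced maps defined near $u_0$ that preserve the order of the endpoints. To perform the task, replace the color and dissection of one such $u$ by those transported from~$u_0$. Every shuffle is still a balanced image of a shuffle of $\cD_0$, so this can be repeated.

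Perform tasks in sequence, each time choosing an item with less than half the diameter of the previous one. Schedule them so that every task that is not eventually destroyed is performed. After finitely many steps, no piece or item larger than a given size changes again. So the process converges to a dissection $\cD$ that follows the rules.

The names and chain branches at a cut point are affected only when an item containing that point is recolored. This happens finitely often, and each time by a balanced map. Thus (1), (3), and (4) persist.

Finally, suppose that a local cut point lies in an infinite descending sequence of pieces $F_0\supset F_1\supset\cdots$ of~$\cD$. Then for some $i$, all later $F_j$ separate two fixed points of $\partial F_i$ in~$\ol{F_i}$. Also, no point lies on the boundary of infinitely many~$F_j$. The rules determine which points of $\partial F_j\cup\partial F_{j+1}$ coincide, and which are connected in $\ol{F_j}\setminus F_{j+1}$. So a sequence in $\cD_0$ with the same labels, colors, and child numbers has the same two properties. Its intersection is a local cut point that lies in no cut of $\cD_0$, which is impossible. This proves (2) for~$\cD$.
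\end{proof}

\subsection{Regular dissections}

Fix $\cD$ as in Proposition~\ref{prop:normal}. Choose a base point $p_F\in C_F$ for each piece, and let $D_F$ be the union of $\ol{C_F}$ with the base points of the children of~$F$. This set is closed. We say that a region $R$ \newword{splits} a set $D$ if $D$ meets $\ol R$ and is not contained in~$R$.

The following lemma is the key to the proof. Its bound is purely topological, so it survives an arbitrary homeomorphism.

\begin{lemma}\label{lem:sparse}
For each $k$ there is an $M$ such that a region with at most $k$ boundary points splits at most $M$ of the sets~$D_F$.
\end{lemma}
\begin{proof}
Let $R$ be such a region. A point lies in at most one cut, and it is a boundary point of at most one shuffle for each of its branches. So only boundedly many $D_F$ meet~$\partial R$. Color the points of $R$ black and the points outside $\ol R$ white. Any other split set $D_F$ contains points of $F$ of both colors, so $F$ meets~$\partial R$. Pieces with the same nonempty intersection with $\partial R$ are nested.

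By an \newword{end} of a piece we mean a branch at one of its boundary points that lies in the piece. Each end is black or white. Using Lemma~\ref{lem:matching}, identify all pieces that have the same label. If too many sets are split, the pigeonhole principle gives pieces $F\supset F'$, at least two generations apart, such that
\begin{itemize}
\item $F\cap\partial R=F'\cap\partial R$,
\item $D_F\cap F$ contains both colors, and
\item some matching $\phi\colon\ol F\to\ol{F'}$ preserves the colors of the ends.
\end{itemize}
The coloring of $F\setminus F'$ is then locally constant. It uses both colors, since $D_F$ misses~$F'$. Extend it from $F\setminus F'$ to $F\setminus\bigcap_j\phi^j(F)$ by requiring it to be $\phi$-invariant.

We claim that the extension is locally constant. It suffices to check this at a point $y\in F\cap\partial F'$. An end of $F'$ at $y$ is not an end of $F$, and $\phi$ is injective on the finite set of ends. So this end has the form $\phi^j(e)$, where $e,\dots,\phi^{j-1}(e)$ are ends of $F$ and $e$ is not an end of~$F'$. All of these ends originally have the color of~$y$. A tail of $e$ lies in $F\setminus F'$, so a tail of $\phi^j(e)$ has that color in the extension as well. This proves the claim.

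The set $\bigcap_j\phi^j(F)$ has at most one point, and it disconnects~$F$. So it is a local cut point that lies in no cut, contradicting Proposition~\ref{prop:normal}(2).
\end{proof}

We call a dissection \newword{regular} if its pieces, cuts, labels, colors, and numberings are definable, and every vertex lies in a cut. Each cell is then the carrier of only finitely many pieces. By Lemma~\ref{lem:Rabin}(2), the pieces fall into finitely many \newword{classes}, such that any two pieces in a class are matched by a canonical map.

\begin{proposition}\label{prop:regular}
Let $h\colon Y\to X$ be a balanced homeomorphism and let $\delta>0$. Then $X$ has a regular dissection that follows the rules of $\cD$, such that every matching from $\cD$ to it is balanced. Each child of the root can be required to lie in the $\delta$-neighborhood of the $h$-image of the corresponding child in~$\cD$.
\end{proposition}
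\begin{proof}
The cells of $X$ have boundedly many boundary points, so by Lemma~\ref{lem:sparse} each of them splits boundedly many of the sets~$h(D_F)$. By Lemma~\ref{lem:coding}, this family can be coded by finitely many sets of cells. With each member we record the images of $\ol{C_F}$, of $p_F$, and of the numbered cut points, or the numbered boundary points for a shuffle. We also record the label and child number of $F$, and the color of the item containing it.

The dissection $h(\cD)$ is definable from this code. Indeed, $F'$ is a child of $F$ exactly when $p_{F'}\in D_F\setminus\ol{C_F}$, and transitive closures are definable. The piece $F$ is the component of $p_F$ in the complement of the closed cuts of its proper ancestors. Its numbered boundary points are found by following the rules up through these ancestors.

So the following is a definable condition on an arbitrary code.
\begin{enumerate}
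\item The code describes a rooted tree of regions, with cuts and children as in a dissection, that follows the rules.
\item Every vertex of $X$ lies in a cut. (This makes the family of pieces null.)
\item Every pair of branches that has the names of a junction of $\cD$ is equivalent to that junction.
\item Each child of the root lies in a prescribed finite union of closed cells, chosen within distance $\delta$ of the corresponding child in~$h(\cD)$ and containing it.
\end{enumerate}
Condition (3) is definable because there are finitely many names, and because the junctions of $X$ are the canonical images of finitely many pairs at regular points.

The code of $h(\cD)$ satisfies these conditions, by Proposition~\ref{prop:normal} and because $h$ is balanced. By Lemma~\ref{lem:Rabin}(1), so does some regular code. Every matching from $\cD$ to the resulting dissection takes junctions to equivalent pairs, so it is balanced by Lemma~\ref{lem:junction}(1).
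\end{proof}

\section{Constructing quasisymmetries}

In this section we find a quasisymmetric matching between two regular dissections, which completes the proof of the classification.

\restate{thm:Main}{\textMain}

\subsection{A test for quasisymmetry}

Consider a dissection whose cuts are all finite. A \newword{level function} is an integer-valued function $\lambda$ on the pieces with the following two properties.
\begin{enumerate}
\item[(L1)] The diameter of $F$ is comparable to $\alpha^{-\lambda(F)}$, and so is the distance between any two of its boundary points.
\item[(L2)] Along descending sequences, $\lambda$ is nondecreasing with bounded increments, and it increases within a bounded number of steps.
\end{enumerate}

\begin{lemma}\label{lem:test}
Let $g\colon X\to Y$ be a homeomorphism that carries one dissection with a level function to another. Suppose that for each cut point $v$ there is a number $\sigma_v$, taken from a fixed finite set, such that
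\[
\lambda(gF)-\lambda(gG)=\sigma_v\bigl(\lambda(F)-\lambda(G)\bigr)+O(1)
\]
for all pieces $F,G$ with $v\in\partial F\cap\partial G$, with a constant independent of~$v$. Then $g$ is a quasisymmetry.
\end{lemma}
\begin{proof}
Give $X$ a new finitely ramified cell structure, whose closed $n$-cells are the closures of the maximal pieces with $\lambda(F)\ge\lambda(X)+n$. We check that it is undistorted both for the metric of $X$ and for the metric pulled back from~$Y$.

Conditions (U2) and (U3) follow from (L1) and~(L2). Two distinct intersecting $n$-cells share a boundary point, and their $\lambda$-values differ by a bounded amount. The hypothesis then gives (U1) for both metrics.

For (U4), join the nearest points of two disjoint $n$-cells by an arc whose diameter is comparable to their distance. After it last leaves the first cell, this arc crosses a neighboring $n$-cell from one boundary point to another. By (L1) and (U1), its diameter is at least a constant times that of the first cell. The lemma now follows from \cite[Theorem~9(1)]{BF}.
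\end{proof}

\subsection{Subdividing shuffles}

Fix a regular dissection. In a shuffle that is an open arc, we now regard each vertex as an item, all of the same color.

The level $\lambda(u)$ of an item is the least $n$ for which $u$ meets~$V_n$. The two boundary points of a shuffle are given the level of its carrier. For an interval $S$, let $\lambda(S)$ be the least level of an item in~$S$. Let $\mu(S)$ be the larger of the levels of the two items or boundary points that bound~$S$.

\begin{lemma}\label{lem:intervals}
There is an integer $c\ge1$ such that the following hold for all intervals $S$, with uniform constants.
\begin{enumerate}
\item $S$ contains an item of each color with level at most $\mu(S)+c$.
\item The boundary points of $S$ are at distance $\gtrsim\alpha^{-\mu(S)}$, and $\diam S\lesssim\alpha^{-\lambda(S)}$.
\item The number of items in $S$ of level at most $\lambda(S)+t$ is bounded in terms of~$t$.
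\end{enumerate}
\end{lemma}
\begin{proof}
There are finitely many classes of pieces, so we may fix the shuffle~$F$. Let $n$ be at least the level of its carrier. Let $W_n$ consist of $\partial F$, the set $C_F\cap V_n$, and the endpoints of the items of level at most~$n$. For an $n$-cell $E$, an item meeting $\ol E$ has level at most $n$ exactly when it meets~$\partial E$. So $W_n\cap\ol E$ is definable from~$E$. By Lemma~\ref{lem:Rabin}(2), the configurations formed in $\ol E$ by $W_n$, the ordered cut, and the colored items fall into finitely many classes.

Two consecutive points of $W_n$ that are not the endpoints of one item bound a segment that misses $V_n$, and hence lies in an $n$-cell. It contains items of every color, and by finiteness these can be found with level at most $n+c$. Taking $n=\mu(S)$ gives~(1).

An arc between distinct points of $W_n$ contains a subarc that joins two points of $W_n\cup V_n$ within one closed $n$-cell. So it has diameter $\gtrsim\alpha^{-n}$, which gives the lower bound in~(2).

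For the upper bound, take $n=\lambda(S)-c-1$. If this is less than the level of the carrier there is nothing to prove. Otherwise every point of $S\cap V_n$ lies in $C_F$, and there is at most one such point, since two would have an item of level at most $n+c$ between them. So $\diam S\lesssim\alpha^{-n}$. Part (3) follows by counting vertices.
\end{proof}

Let $K=2mc$, where $m$ bounds the number of colors, and let $K_1=K+2c$. An interval is \newword{admissible} if $\mu(S)\le\lambda(S)+K$. Every shuffle is admissible, and admissible intervals satisfy~(L1).

\begin{lemma}\label{lem:subdivide}
For each $T$ and each $N$ that is large in terms of $T$, there is an $L$ with the following property. Given an admissible interval $S$ and real numbers $t_1,t_2\in[K_1,T]$, we can select items in $S$ so that:
\begin{enumerate}
\item Their colors, read in order, run through the list of colors exactly $N$ times.
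\item The complementary intervals are admissible and have level greater than~$\lambda(S)$. These intervals and the selected items have level at most $\lambda(S)+L$.
\item The first and last intervals have levels within $K_1$ of $\lambda(S)+t_1$ and $\lambda(S)+t_2$, respectively.
\end{enumerate}
\end{lemma}
\begin{proof}
Call an interval \newword{good} if $\mu\le\lambda$. By Lemma~\ref{lem:intervals}(1), dividing a good interval at an item of least level gives two good intervals, whose levels exceed the old level by at most~$c$.

Put $n=\lambda(S)$, and select all items of level at most $n+K+c$. There are at least two. The complementary intervals are good, and their levels lie in $(n,n+K_1]$. Divide the first interval repeatedly as above until its level lies in $[n+t_1,n+t_1+c]$, and treat the last interval similarly. All items selected so far have level at most $n+T$, so their number is bounded in terms of~$T$. Now divide intervals other than the first and last until exactly $N$ items have been selected.

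Finally, complete each of these $N$ items to a full list of colors. This requires at most $2m$ further items, in a prescribed order, from each good interval~$S_0$. By Lemma~\ref{lem:intervals}(1), they can be chosen one after another with levels at most $\lambda(S_0)+K$. The resulting intervals are admissible, and their levels lie between $\lambda(S_0)$ and $\lambda(S_0)+K+c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
We may use the standard metrics. Limits of quasisymmetries are balanced by Lemma~\ref{lem:junction}(2).

Conversely, let $h\colon X\to Y$ be balanced. Choose $\cD$ by Proposition~\ref{prop:normal}, and apply Proposition~\ref{prop:regular} to $h^{-1}$ and to the identity of~$Y$. We obtain regular dissections of $X$ and $Y$ such that every matching between them is balanced. By taking $\epsilon$ and $\delta$ small, we can make all of these matchings as close to $h$ as we like. It remains to find one that is a quasisymmetry. We use common constants $c$ and $m$ for the two dissections.

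For a piece with a finite cut, let $\lambda(F)$ be the least $n$ for which $F$ meets~$V_n$. We refine both dissections from the top down, pairing off pieces as we go. For a pair with finite cuts, the rule pairs off the children. For a pair of admissible intervals, we apply Lemma~\ref{lem:subdivide} on both sides with the same $N$, cut at the endpoints of the selected items, and pair off the results in order. By Lemma~\ref{lem:matching}, the pairing made up to any stage extends to a matching. We must still specify the numbers~$t_i$.

Let $v$ be a cut point, and follow the paired pieces $(F_j,F_j')$ that contain a given branch at~$v$. While their cuts are finite, the classes of $F_j$ and $F_j'$ and the position of the branch determine the same data for $j+1$. So either we reach a pair of intervals within a bounded number of steps, or the branch is a chain branch and the data are eventually periodic. In the second case
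\[
\lambda(F_j)-\lambda(F_0)=sj+O(1)\qquad\text{and}\qquad\lambda(F_j')-\lambda(F_0')=s'j+O(1),
\]
where $s$ and $s'$ come from a finite set of positive numbers and the constants are uniform.

Any matching that extends the pairing has exponent $(s'\log\alpha_Y)/(s\log\alpha_X)$ along this branch. Such a matching is balanced, and chain branches are rigid. So $s'/s$ has the same value $\sigma_v$ for all chain branches at~$v$. If there are no chain branches at $v$, put $\sigma_v=1$.

Now consider a branch at $v$ that reaches a pair of intervals. For paired intervals $(S,S')$ along it, put $e=\lambda(S')-\sigma_v\lambda(S)$, and let $e_0$ be the first such value. We maintain the inequality
\[
|e-e_0|\le(1+\sigma_v)K_1.
\]
When subdividing $S$ and $S'$, use numbers $t,t'\in[K_1,T]$ at this end that satisfy $t'-\sigma_vt=e_0-e$. By Lemma~\ref{lem:subdivide}(3), the inequality then holds for the next pair. The required $T$ depends only on $K_1$ and the finitely many possible values of $\sigma_v$, so $T$, $N$, and $L$ can be fixed once and for all.

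The levels of nested intervals strictly increase, so every item is eventually selected. We obtain isomorphic dissections with finite cuts, and hence a matching~$g$. On each side $\lambda$ is a level function, by Lemmas~\ref{lem:intervals} and~\ref{lem:subdivide} and because the original pieces and items have finitely many shapes.

Along every branch at $v$, the quantity $\lambda(gF)-\sigma_v\lambda(F)$ stays within a uniform constant of its value on the piece whose cut contains~$v$. By Lemma~\ref{lem:test}, $g$ is a quasisymmetry.
\end{proof}

\section{Finitely ramified Julia sets}\label{sec:Julia}

In this section we deduce Theorems~\ref{thm:Julia}, \ref{thm:Uni}, and~\ref{thm:Ex}.

\subsection{Subhyperbolic maps}

For hyperbolic maps, the metric statement below is \cite[Theorem~16]{BF}. Bonk, Hlushchanka, and Meyer prove closely related estimates for semihyperbolic maps~\cite{BHM}.

\begin{proposition}\label{prop:finitetype}
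Let $f$ be subhyperbolic, and suppose that its Julia set $J$ is connected and has a finite invariant branch cut~$S$. Then $J$ is a fractal of finite type, and the spherical metric is undistorted.
\end{proposition}
\begin{proof}
The set $J$ is locally connected, and $f$ expands an orbifold metric near it \cite[\S19]{Mil}. Since $J$ is not the whole sphere, we may assume that $\infty$ lies in an attracting cycle and use the Euclidean metric. Enlarge $S$ to contain the postcritical points in~$J$. Then $f^n$ maps each component of $J\setminus f^{-n}(S)$ homeomorphically onto a component of $J\setminus S$.

A repelling periodic point has finitely many branches. Indeed, by linearization any finite number of them give equally many components of $J$ in a fixed punctured disk that all cross a fixed circle, and local connectivity bounds this number. So the points of $f^{-n}(S)$ have finitely many branches too.

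For $n\ge1$, let $V_n$ be the set of local cut points in $f^{-n}(S)$. Omitting the points with one branch does not change the closed cells. The type of an $n$-cell records the corresponding component of $J\setminus S$, which of its ends lie at a common point, and which lie at omitted points. The canonical maps are the branches of $f^{-m}\circ f^n$.

Choose finitely many small round disks whose concentric half-size disks cover $J$, and which meet the postcritical set at most in their centers. Identify each with the unit disk. On a component of the preimage of such a disk we have $f^n=\xi^d$, where $\xi$ is conformal onto the unit disk and $d$ is uniformly bounded. By expansion, the diameters of these components tend to~$0$. Each component of $J\setminus S$ is a finite union of connected sets that lie in half-size disks, so the diameters of the $n$-cells tend to $0$ as well.

Fix $N$ so that any two intersecting closed $N$-cells lie in one half-size disk. Then $\xi$ carries any two intersecting closed $(n+N)$-cells, together with all of their subcells, to one of finitely many configurations. By the Koebe distortion theorem, it is a similarity on them up to a bounded factor. Conditions (U1)--(U4) follow.
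\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Julia}]
Combine Proposition~\ref{prop:finitetype} with Theorem~\ref{thm:Main}. A postcritically finite polynomial has a finite invariant branch cut by the argument used in~\cite{BF}. Namely, join each critical value to $\infty$ by internal and external rays that land at preperiodic points. The complementary components of the resulting graph are simply connected and evenly covered, so the forward orbits of the landing points form a branch cut.
\end{proof}

Here and below, ``preperiodic'' includes periodic. A regular point $x$ of $J$ is a vertex or is fixed by a canonical contraction, so it is preperiodic. Near a point of period $p$, the inverse of $f^p$ shifts levels by $p$ and is conformally conjugate to a linear contraction. Near a preimage, the relevant iterate is a power map in conformal coordinates. Hence $\log|z-x|/\log d(z,x)$ has a positive limit as $z\to x$, which is the same along all branches. So equality of exponents can be tested in either metric.

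\subsection{Unicritical polynomials}

\restate{thm:Uni}{\textUni}

We use the following standard facts about a postcritically finite polynomial with Julia set~$J$ (see \cite{DH,Poi}). Any two points of the filled Julia set are joined by a unique regulated arc. The Jordan curves in $J$ are the boundaries of the bounded Fatou components, and we call them \newword{circles}. Each component of the complement of a circle in $J$ is attached to it at one point. The components of $J\setminus\{x\}$ correspond to the sectors between the external rays landing at~$x$. Finally, the polynomial is \newword{expansive}: a regulated arc between two distinct preperiodic points of $J$ has a forward image containing a critical point.

We also need the structure of orbit portraits for a unicritical polynomial \cite{Mil2,EMS}. If at least two rays land at a periodic point, then either the first return map permutes them transitively, or there are exactly two and it fixes both. Moreover, some point of the cycle, called \newword{characteristic}, has a sector that contains the critical value and no point of the cycle.

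\begin{lemma}\label{lem:symmetric}
Let $f$ be a postcritically finite unicritical polynomial. Any two $0$-rigid branches at a point $x\in J$ are related by a homeomorphism of exponent~$1$.
\end{lemma}
\begin{proof}
We may assume that the branches are distinct, so that $x$ is preperiodic. An iterate of $f$ maps each branch at $x$ homeomorphically to a branch at a periodic point, always with the same exponent. So we may assume that $x$ is periodic.

A branch $\beta$ at $x$ that runs along a circle is $0$-flexible. Indeed, some iterate of $f$ fixes $x$ and acts on this circle as $z\mapsto z^m$ with $m\ge2$. So the iterated preimages of $x$ are dense in the circle, and at each of them the branch pointing in the same direction as $\beta$ maps onto~$\beta$.

If a component of $J\setminus\{x\}$ contains more than one branch at $x$, then each of them runs along a circle. So a $0$-rigid branch is the only branch in its sector. If the first return map permutes the sectors transitively, we are done.

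Otherwise there are two sectors, both fixed, and each contains a single branch. We may assume that $x$ is characteristic. We will show that the branch $\beta$ in the sector not containing the critical value is $0$-flexible, which is a contradiction.

Let $I$ be a short regulated arc from $x$ to a preperiodic point of $J$ in this sector. Some $f^j(I)$ contains the critical value. The path $f^j|_I$ starts at another point of the cycle, or leaves $x$ through the sector of~$\beta$. In either case it must later arrive at $x$ from that sector. So there is an interior point $w$ of $I$ whose branch facing $x$ is mapped onto~$\beta$ by~$f^j$.

Repeat this argument inside that copy of~$\beta$. We find a point $w'$ between $x$ and $w$ whose branch facing $w$ is homeomorphic to~$\beta$. When $I$ is short, every approach arc of a fixed tail of $\beta$ arrives at $w'$ through this branch. So $\beta$ is $0$-flexible.
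\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Uni}]
Let $h$ be any partial homeomorphism between Julia sets of this kind, and let $\beta_1,\beta_2$ be $0$-rigid branches at one point. By Lemma~\ref{lem:symmetric}, there are maps $\beta_1\to\beta_2$ and $h(\beta_2)\to h(\beta_1)$ of exponent~$1$. By Proposition~\ref{prop:exponents}(3), $h$ therefore has the same exponent along $\beta_1$ and~$\beta_2$.

So every partial homeomorphism is $1$-balanced. The recursion in Definition~\ref{def:balanced} then stops at once, and every homeomorphism is balanced. Now apply Theorem~\ref{thm:Julia}.
\end{proof}

\subsection{Homeomorphic Julia sets that are not equivalent}

\restate{thm:Ex}{\textEx}

Given integers $a,b\ge1$, let $H$ be an arc with vertices
\[
c'_{2b+1}<\dots<c'_1<0<c_1<\dots<c_{2a+1},
\]
and with straight angles at the interior vertices. Let $0$ be fixed with local degree~$1$. Let $c_i$ have local degree $2$, and map it to $c_{2a+1}$ if $i$ is odd and to $c_{2a}$ if $i$ is even. Treat the $c_i'$ in the same way, using $b$ in place of~$a$.

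Poirier proved that every expansive abstract Hubbard tree is realized by a postcritically finite polynomial~\cite{Poi}. His condition concerns only edges joining two vertices that never land on critical cycles, and $H$ has no such edge. So $H$ is the Hubbard tree of a hyperbolic polynomial $f=f_{a,b}$ of degree $2a+2b+3$. Let $J_{a,b}$ be its Julia set, which is connected.

The edge $[c_{2a},c_{2a+1}]$ maps homeomorphically onto itself, so by expansivity it contains exactly one Julia point. Every edge $[c_i,c_{i+1}]$ maps homeomorphically onto this edge, and $[0,c_1]$ maps homeomorphically onto $[0,c_{2a+1}]$. So, again by expansivity, the Julia points of $(0,c_{2a+1}]$ form a sequence $p_j\to0$ with $f(p_{j+2a})=p_j$. There is a similar sequence $p_j'$ on the other side. Placing the vertex $0$ at the origin and writing $\rho=|f'(0)|$, we have
\begin{equation}\label{eq:rates}
|p_j|\asymp\rho^{-j/(2a)}\qquad\text{and}\qquad|p'_j|\asymp\rho^{-j/(2b)}.
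\end{equation}

The trees $f^{-n}(H)$ increase, they branch only at centers of Fatou components, and they eventually contain every such center. So every cut point of $J_{a,b}$ lies in one of them and has exactly two complementary components. There are two kinds of cut point. The \newword{contact points} are the iterated preimages of the $p_j$ and $p_j'$. Each lies on two circles, and they are dense in every circle. The \newword{gluing points} are the iterated preimages of $0$, and they lie on no circle.

A \newword{string} is a regulated arc from a contact point to a gluing point that contains no other gluing point. It passes through a sequence of successively touching Fatou components that converges to the gluing point.

\begin{lemma}\label{lem:homeomorphic}
The sets $J_{a,b}$ are all homeomorphic.
\end{lemma}
\begin{proof}
We dissect $J_{a,b}$ using four labels besides that of the root. Pieces labelled $L$ and $M$ are complementary components of a gluing point and of a contact point, respectively. A piece labelled $N$ is the part of $J_{a,b}$ between the two ends of a string. A piece labelled $A$ is an open arc of a circle, together with everything attached to it. The rules are as follows.
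\begin{itemize}
\item Cut the root at $0$, leaving $L,L$.
\item In $L$, choose a string from the boundary point and cut at its other end, leaving $N,M$.
\item In $M$, do the same, leaving $N,L$.
\item Cut $N$ at the next contact point of its string, leaving $A,A,N$.
\item The piece $A$ is a shuffle whose cut is its arc. Each item is a contact point with one child~$M$.
\end{itemize}
These rules do not depend on $a$ or~$b$. By Lemma~\ref{lem:matching}, it suffices to choose the strings so that the pieces form a null family.

Enumerate the bounded Fatou components. Given a piece labelled $L$ or $M$, let $W$ be the first component whose boundary lies in its closure. The regulated arc from the boundary point of the piece to $W$ contains finitely many gluing points. For $L$, choose a string that is an initial part of this arc. For $M$, end the string at the first gluing point on the arc.

If there is no such gluing point, continue through $W$ along a lift of the arc from a fixed critical point to~$0$. This is possible because a high iterate of $f$ maps $W$ to a fixed Fatou component with degree at least two, so there are at least two such lifts starting at the center of~$W$.

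While $W$ remains the target, each step from $M$ to $L$ passes one gluing point on the way to it. By induction along the enumeration, every Fatou component eventually lies on a chosen string. So every contact point is cut. The two fixed contact points form a branch cut, and the associated vertices are all contact points. Hence the pieces form a null family.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Ex}]
Let $h\colon J_{a,b}\to J_{\bar a,\bar b}$ be a quasisymmetry. The gluing points are exactly the cut points that lie on no Jordan curve, so $h(0)$ is a gluing point. After composing with an iterate of $f_{\bar a,\bar b}$, which is conformal near $h(0)$, we obtain a local quasisymmetry that takes $0$ to~$0$.

Near $0$, the sequences $(p_j)$ and $(p_j')$ are the one-point walls of the two branches. So they are carried to the corresponding sequences for $J_{\bar a,\bar b}$, up to shifting the indices and possibly exchanging the sequences.

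By \eqref{eq:rates} we have $|p_{aj}|\asymp|p'_{bj}|$, so the images of these points are also at comparable distances from~$0$. Applying \eqref{eq:rates} again, we find that $a/b$ equals $\bar a/\bar b$ or $\bar b/\bar a$. Thus the sets $J_{a,1}$ are pairwise inequivalent, while they are homeomorphic by Lemma~\ref{lem:homeomorphic}.
\end{proof}

\appendix
\section{Definable Sets}\label{app}

Number the children and boundary points of each cell compatibly with the canonical maps. The cells, labelled by their types, then form a tree that is \newword{regular}, meaning that it has finitely many isomorphism classes of labelled subtrees. A set of cells is regular if the tree remains regular when that set is marked.

Formulas of monadic second-order logic may refer to types and numbered children, and may quantify over cells and sets of cells. We also allow finitely many regular sets as parameters. We use two theorems of Rabin \cite{Rab1,Rab2}; see \cite{Tho} for an exposition.
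\begin{enumerate}
\item[(R1)] For each formula there is a finite nondeterministic tree automaton that accepts exactly the markings of the tree that satisfy it.
\item[(R2)] If such an automaton accepts some marking, then it accepts a regular one.
\end{enumerate}

A point of $X$ is represented by an infinite path from the root. Two paths represent the same point exactly when their closed cells meet at every level. This relation is definable, since each boundary point of a cell can be traced up the tree to the cell in which it first appears as a vertex.

The paths that lie in a given set of cells represent a closed set, and every closed set $K$ arises in this way from $\{E:\ol E\cap K\ne\emptyset\}$. This set of cells is regular exactly when $K$ is. So formulas can quantify over points and over closed and open sets, and can express closure, connectedness, and separation. The canonical image of a fixed regular set in a variable cell is also definable, by running a finite automaton down from that cell.

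\begin{proof}[Proof of Lemma~\ref{lem:Rabin}]
Part (1) follows from (R1) and~(R2).

For (2), code closed subsets of $\ol E$ by sets of descendants of $E$, and take an automaton for each relation. Classify $E$ by its subtree, marked with the parameters, and by the set of states at $E$ that extend to an accepting run on the rest of the tree. There are finitely many classes, each is definable, and the class of $E$ determines which markings below $E$ are accepted.

For (3), a connected set whose carrier is an $n$-cell $E$ contains a point of $E\cap V_{n+1}$. So each cell is the carrier of finitely many members of the family, and we can apply~(2).
\end{proof}

\begin{lemma}\label{lem:coding}
Let $(D_i)$ be a family of closed sets, each with more than one point, such that each cell splits at most $M$ of them. Suppose that each $D_i$ has a bounded number of distinguished closed subsets and a mark from a finite set. Then these data can be coded by finitely many sets of cells. Each index is represented by a cell together with a number from a finite range, and its data are definable from the code by fixed formulas.
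\end{lemma}
\begin{proof}
The \newword{track} of $D_i$ consists of its carrier and all descendants of the carrier whose closures meet~$D_i$. This is a subtree whose infinite paths represent~$D_i$. Every cell in it other than the carrier splits $D_i$, so each cell lies in boundedly many tracks.

List the tracks in order of the levels of their roots. An earlier track that meets a given track contains the root of that track. So we can greedily assign numbers from a finite range to the tracks, in such a way that tracks with the same number are disjoint.

For each number, record the union of its tracks, the unions of the subtrees for the distinguished subsets, and the sets of roots with each mark. A track is recovered by descending from its root within the corresponding union, without passing another root that has the same number.
\end{proof}

\end{document}
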